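\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Voisin's conjecture for elliptic K3 surfaces]{Birational involutions and Voisin's conjecture on zero-cycles for elliptic K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

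\begin{abstract}
Voisin conjectured that two zero-cycles $\alpha,\beta$ of degree zero on a K3 surface $S$ always satisfy $\alpha\times\beta=\beta\times\alpha$ in $\CH_0(S\times S)$. This has been verified for Kummer surfaces and some other special families. We prove it for every elliptic K3 surface, and hence for every K3 surface of Picard number at least five. We also prove the corresponding conjecture for Schoen's Calabi--Yau threefolds. As an application, we obtain the generalized Hodge conjecture for the square of a very general elliptic K3 surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

For a smooth complex projective variety $X$, let $\CH_0(X)$ be the group of zero-cycles modulo rational equivalence.

By a theorem of Mumford \cite{Mum68}, this group is infinite-dimensional when $X$ is a surface with a nonzero holomorphic $2$-form. In the other direction, the generalized Bloch conjecture predicts that holomorphic forms control all the relations between zero-cycles that come from correspondences. If $H^0(X,K_X)$ is one-dimensional, then its exterior square vanishes, and Voisin pointed out what this should imply for $X\times X$.

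\begin{conjecture}[\cite{Voi96}, see also \cite{Voi14}]\label{conj}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ with $h^{n,0}(X)=1$ and $h^{j,0}(X)=0$ for $0<j<n$. If $\alpha,\beta\in\CH_0(X)$ have degree zero, then
\[
\alpha\times\beta=(-1)^n\,\beta\times\alpha\quad\text{in }\CH_0(X\times X).
\]
\end{conjecture}

The basic case is that of K3 surfaces, and the first examples were given in the same paper.

\begin{theorem}[\cite{Voi96}]\label{thm:voisin}
Conjecture \ref{conj} holds for Kummer surfaces, and for the K3 surfaces obtained by resolving a double plane branched along two cubics.
\end{theorem}

Further special families of surfaces were treated by Laterveer \cite{Lat16}, and examples in higher dimension can be found in \cite{BLP20} and \cite{LV20}. Many of these results rely on the variety having a finite-dimensional motive. We prove the conjecture for all elliptic surfaces to which it applies, with no hypothesis on the motive.

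\begin{theorem}\label{thm:main}
Let $S$ be a smooth projective surface with $p_g(S)=1$ and $q(S)=0$ which has a fibration in curves of genus one. Then Conjecture \ref{conj} holds for $S$. In particular, it holds for:
\begin{enumerate}
\item[(a)] every elliptic K3 surface, with or without a section;
\item[(b)] every projective K3 surface of Picard number at least $5$.
\end{enumerate}
\end{theorem}

Part (b) contains Theorem \ref{thm:voisin}. Part (a) covers infinitely many $18$-dimensional families, for instance the smooth quartics containing a line. It also covers the Wehler surfaces of multidegree $(2,2,2)$ in $(\PP^1)^3$. We know of no earlier result that applies to a very general elliptic K3 surface. We do not prove the conjecture for K3 surfaces without an elliptic fibration.

The proof uses birational involutions with rationally connected quotient. Such an involution acts by $-1$ on zero-cycles of degree zero. We recall this in Section \ref{sec:prelim}, together with some facts on singularities. In Section \ref{sec:factor} we construct a generically finite map $S\times S\dashrightarrow I$ which loses no information about the cycles $\alpha\times\beta$, and which turns the exchange of the two factors into a product of two involutions of $I$. One of them has a rational quotient. In Section \ref{sec:fano} we show that, for general $S$ with a section, the quotient by the other is birational to a klt Fano hypersurface of degree $24$ in $\PP(1,1,1,4,6,12)$.

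The fourfold $I$ is fibred by the K3 surfaces that Inose \cite{Ino78} attached to pairs of elliptic curves; see also \cite{Shi06} and \cite{KK17}. The idea of replacing a fibration by a related one of smaller Kodaira dimension, without changing the relevant zero-cycles, is due to Bloch, Kas and Lieberman \cite{BKL76}.

The argument also works for the $19$-dimensional family of Calabi--Yau threefolds introduced by Schoen \cite{Sch88}, and we treat the two cases together.

\begin{theorem}\label{thm:schoen}
Let $S_1,S_2\to\PP^1$ be relatively minimal rational elliptic surfaces with a section, and assume that $X=S_1\times_{\PP^1}S_2$ is smooth. Then Conjecture \ref{conj} holds for $X$.
\end{theorem}

Section \ref{sec:hodge} contains the consequences for cohomology. For the varieties above, $\bigwedge^2H^n(X,\Q)$ is supported on a divisor of $X\times X$. For a very general elliptic K3 surface $S$, this gives the whole generalized Hodge conjecture for $S\times S$.

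\section{Preliminaries}\label{sec:prelim}

We work over $\CC$. This section fixes the notation and collects the tools used later.

\subsection{Zero-cycles and rational maps}

The group $\CH_0$ is a birational invariant of smooth projective varieties, and it is generated by the points of any dense open subset. For an arbitrary variety $V$, we write $A_0(V)$ for the degree zero part of $\CH_0(\widetilde V)\otimes\Q$, where $\widetilde V$ is a smooth projective model of $V$. If $V$ is rationally connected, in particular if it is unirational, then $A_0(V)=0$.

A dominant and generically finite rational map $f\colon V\dashrightarrow V'$ induces maps $f_*$ and $f^*$ between these groups. On general points they are given by the image and by the sum of the preimages, and $(g\circ f)_*=g_*f_*$.

\begin{lemma}\label{lem:quot}
Let $\Gamma$ be a finite group of birational automorphisms of $V$, with quotient map $f\colon V\dashrightarrow V/\Gamma$.
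\begin{enumerate}
\item The map $f_*$ is injective on $A_0(V)^\Gamma$.
\item If $\Gamma$ is generated by an involution $\gamma$ and $V/\Gamma$ is rationally connected, then $\gamma_*=-1$ on $A_0(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluating on general points gives $f^*f_*=\sum_{\gamma\in\Gamma}\gamma_*$. Both statements follow.
\end{proof}

\begin{lemma}[cf.\ \cite{BKL76}]\label{lem:bkl}
Let $V$ and $V'$ be fibred in curves of genus one over a variety $B$, and let $\mu\colon V\dashrightarrow V'$ be a map over $B$. Assume that on a general fibre $\mu$ is the quotient by the group of $m$-torsion translations. Then $\mu^*\mu_*=m^2$. In particular, $\mu_*$ is injective on $A_0(V)$.
\end{lemma}

\begin{proof}
Let $p\in V$ be general and let $C$ be the smooth projective curve of genus one through $p$. Then $\mu^*\mu_*[p]=\sum_e[p+e]$, where $e$ runs over the $m$-torsion of the Jacobian of $C$. The elements of $(\Z/m\Z)^2$ add up to zero, so this divisor is linearly equivalent to $m^2[p]$ on $C$.
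\end{proof}

The next two theorems let us use rational coefficients and mildly singular models.

\begin{theorem}[\cite{Roi80}]\label{thm:roitman}
If $V$ is smooth and projective with $q(V)=0$, then $\CH_0(V)$ is torsion-free.
\end{theorem}

\begin{theorem}[\cite{CTP16}, Proposition 1.8]\label{thm:ctp}
Let $f\colon V\to V'$ be a proper morphism. Assume that for the fibre $W$ over any scheme-theoretic point, the degree map $\CH_0(W_L)\to\Z$ is bijective for every extension $L$ of the residue field. Then $f_*\colon\CH_0(V)\to\CH_0(V')$ is bijective.
\end{theorem}

\subsection{Rational singularities and Fano varieties}

We will obtain rational connectedness from the following result.

\begin{theorem}[\cite{Zha06}, \cite{HM07}]\label{thm:zhang}
A projective variety with klt singularities and ample anticanonical class is rationally connected.
\end{theorem}

Toric singularities are rational, and rational Gorenstein singularities are canonical \cite{KM98}. We need two more criteria for rational singularities.

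\begin{theorem}[\cite{Fle81}, \cite{Wat83}]\label{thm:fw}
Let $Z\subset\A^m$ be a normal hypersurface which is homogeneous for some positive weights. If $Z\setminus\{0\}$ has rational singularities and the degree of $Z$ is smaller than the sum of the weights, then $Z$ has rational singularities.
\end{theorem}

\begin{lemma}\label{lem:morse}
Let $T$ be a variety with rational singularities. Let $Z=\{Q=0\}\subset T\times\A^m$ be a hypersurface whose general fibre over $T$ is smooth in codimension one. Let $(t,x)\in Z$, and assume that the expansion of $Q(t,\cdot)$ at $x$ has a nonzero linear term, or a quadratic term of rank at least $2$. Then $Z$ has rational singularities at $(t,x)$.
\end{lemma}

\begin{proof}
If the linear term is nonzero, then $Z\to T$ is smooth at $(t,x)$. Otherwise, the Morse lemma with parameters gives local analytic coordinates in which $Q=vw-f$. Here $f$ is a function on a small open subset $U$ of $T\times\A^{m-2}$, and $f\neq0$ by the assumption on the general fibre.

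Choose a resolution $\widetilde U\to U$ on which $f$ has simple normal crossings, and let $\widetilde Z\subset\widetilde U\times\A^2$ be given by $vw=f$. Locally $f$ is a monomial, so $\widetilde Z$ has toric singularities. The induced map $\pi\colon\widetilde Z\to Z$ is proper and bimeromorphic. Since $U$ has rational singularities, pushing forward the sequence
\[
0\longrightarrow\OO_{\widetilde U\times\A^2}\xrightarrow{\ vw-f\ }\OO_{\widetilde U\times\A^2}\longrightarrow\OO_{\widetilde Z}\longrightarrow0
\]
gives $R\pi_*\OO_{\widetilde Z}=\OO_Z$. As $\widetilde Z$ has rational singularities, so does $Z$.
\end{proof}

\subsection{Elliptic surfaces and their fibre products}\label{subsec:setup}

Let $r\in\{1,2\}$, and put $d=2/r$ and $n=r+1$. For $1\leq j\leq r$, let $S_j\to\PP^1$ be a relatively minimal elliptic surface with a section and with $\chi(\OO_{S_j})=d$. It is the minimal resolution of a Weierstrass model $\overline S_j$ with at most rational double points, given by
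\[
y^2=x^3+a_j(t)x+b_j(t).
\]
Here $a_j$ and $b_j$ are binary forms of degrees $4d$ and $6d$, written in an affine coordinate $t$. The discriminant $\delta_j=4a_j^3+27b_j^2$ is a nonzero binary form of degree $12d$.

If $r=1$, let $X=S_1$, which is a K3 surface. If $r=2$, the surfaces $S_j$ are rational; we let $X=S_1\times_{\PP^1}S_2$ and assume that it is smooth. In both cases $\dim X=n$. We call $X$ \emph{general} if the binary form $\prod_j\delta_j$ has no multiple root. This is a nonempty open condition on the coefficients.

Let $\iota_j$ be the involution of $X$ given by $y\mapsto-y$ on $S_j$. The quotient $X/\iota_j$ is rational. Indeed, its function field is $\CC(t,x)$ if $r=1$, and $\CC(S_{3-j})(x)$ if $r=2$. By Lemma \ref{lem:quot},
\begin{equation}\label{eq:iota}
(\iota_j)_*=-1\quad\text{on }A_0(X).
\end{equation}

Let $\sigma$ be the involution that exchanges the factors of $X\times X$. Let $P\subset A_0(X\times X)$ be the span of the cycles $\alpha\times\beta$ with $\alpha,\beta\in A_0(X)$. By Theorem \ref{thm:roitman}, Conjecture \ref{conj} for $X$ says that $\sigma_*=(-1)^n$ on $P$.

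\section{Factoring the involution \texorpdfstring{$\sigma$}{sigma}}\label{sec:factor}

Here we construct a map $\Phi\colon X\times X\dashrightarrow I$ such that $\Phi_*$ is injective on $P$ and $\sigma$ descends to a product of $n$ involutions of $I$. We start with a Weierstrass form for a particular plane cubic.

\begin{lemma}\label{lem:cubic}
Let $C$ be a smooth plane cubic over a field of characteristic zero, with affine equation $x^3+Ax+c=z^3+Bz$. Put $q=x^2+xz+z^2$ and
\[
\xi_0=3q+A+B,\qquad \eta_0=\tfrac32\bigl(3q(x+z)+(A+2B)x+(2A+B)z\bigr).
\]
Then $(\xi_0,\eta_0)$ is an isomorphism from $C$ to the curve
\[
\eta_0^2=\xi_0^3-3AB\,\xi_0-A^3-B^3-\tfrac{27}{4}c^2,
\]
and $d\xi_0/(2\eta_0)=dz/(3x^2+A)$.
\end{lemma}

\begin{proof}
Set $\ell=q+A$ and $m=q+B$. The equation of $C$ and the definition of $\eta_0$ become
\begin{equation}\label{eq:linear}
\ell x-mz=-c,\qquad (\ell+2m)x+(2\ell+m)z=\tfrac23\eta_0 .
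\end{equation}
We have the polynomial identities
\begin{align*}
4q(\ell^2+\ell m+m^2)&=3(\ell x-mz)^2+\bigl((\ell+2m)x+(2\ell+m)z\bigr)^2,\\
9q(\ell^2+\ell m+m^2)&=\xi_0^3-3AB\,\xi_0-A^3-B^3 .
\end{align*}
Together with \eqref{eq:linear}, they give the Weierstrass equation.

The function $q$ has a pole at the point at infinity where $x=z$, so it is not constant. Hence the determinant $2(\ell^2+\ell m+m^2)$ of the system \eqref{eq:linear} is not zero, and $x,z$ are rational functions of $\xi_0,\eta_0$. The map is therefore birational. Its target is a plane cubic of geometric genus one, so it is an isomorphism.

Finally, let $\omega=dz/(3x^2+A)=dx/(3z^2+B)$. Then
\[
dq=\bigl((2x+z)(3z^2+B)+(x+2z)(3x^2+A)\bigr)\,\omega=\tfrac23\eta_0\,\omega,
\]
so $d\xi_0=2\eta_0\,\omega$.
\end{proof}

Fix one of the surfaces $S=S_j$, and omit the index for the moment. We use coordinates $(t,x,y)$ and $(t',x',y')$ on the two factors of $S\times S$. We write $a,b,\delta$ for the values of the three forms at $t$, and $a',b',\delta'$ for their values at $t'$. Put
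\[
k=\CC(t,t'),\qquad u=y/y' .
\]
Over $k(u)$ we consider two plane cubics, each with a regular differential:
\begin{align*}
C&\colon\ x^3+ax+b=u^2\,(x'^3+a'x'+b'), & \omega_C&=\frac{u\,dx'}{3x^2+a}=\frac{u^{-1}\,dx}{3x'^2+a'},\\
E&\colon\ \eta^2=\xi^3-3aa'\xi+\tfrac{27}{2}bb'-\tfrac14\bigl(\delta u^{-2}+\delta'u^2\bigr), & \omega_E&=\frac{d\xi}{2\eta}.
\end{align*}
The curve $C$ is smooth because $\delta\delta'\neq0$ and $u$ is transcendental over $k$. It is Inose's pencil on a Kummer surface, and it is known that $E$ is its Jacobian \cite{Ino78,Shi06,KK17}. We include a proof, since we need to keep track of the symmetries.

\begin{proposition}\label{prop:mu}
There is a morphism $\mu\colon C\to E$ over $k(u)$ which is geometrically the quotient by the $3$-torsion translations. Regard $\xi$ and $\eta$ as rational functions on $S\times S$ by means of $\mu$. Then:
\begin{enumerate}
\item each of the involutions $y\mapsto-y$ and $y'\mapsto-y'$ sends $(\xi,\eta,u)$ to $(\xi,-\eta,-u)$;
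\item the exchange of the two factors sends $(\xi,\eta,u)$ to $(\xi,\eta,u^{-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $s$ in an algebraic closure of $k(u)$ with $s^3=u^2$. Apply Lemma \ref{lem:cubic} with
\[
z=sx',\qquad A=a,\qquad B=a's^2,\qquad c=b-b'u^2 .
\]
The resulting equation is
\[
\eta_0^2=\xi_0^3-3aa's^2\xi_0+\tfrac{27}{2}bb'u^2-\tfrac14(\delta+\delta'u^4).
\]
The substitution $\xi_0=s\xi$, $\eta_0=u\eta$ turns it into the equation of $E$. It turns the identity $d\xi_0/(2\eta_0)=dz/(3x^2+A)$ into $\omega_E=\omega_C$. So over the algebraic closure there is an isomorphism $\theta\colon C\to E$ with $\theta^*\omega_E=\omega_C$.

Let $p_1,p_2,p_3$ be the points at infinity of $C$. Using the group law of $E$, define
\[
\mu(p)=3\theta(p)-\theta(p_1)-\theta(p_2)-\theta(p_3).
\]
Two isomorphisms that match the differentials differ by a translation, so $\mu$ does not depend on $\theta$. In particular it is Galois invariant, and thus defined over $k(u)$. Its fibres are the orbits of the $3$-torsion translations.

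The involutions in (1) replace $u$ by $-u$. This leaves $C$, $E$ and $\omega_E$ unchanged, and changes the sign of $\omega_C$. Hence it replaces $\theta$ by $-\theta$ and $\mu$ by $-\mu$. The involution in (2) exchanges $(t,x)$ with $(t',x')$ and inverts $u$. The formulas above show that this preserves $(C,\omega_C)$, the set $\{p_1,p_2,p_3\}$ and $(E,\omega_E)$. Hence it preserves $\mu$.
\end{proof}

Now define
\[
G=\xi^3-3aa'\xi+\tfrac{27}{2}bb'-\eta^2,\qquad \zeta=\tfrac14\bigl(\delta'u^2-\delta u^{-2}\bigr).
\]
The equation of $E$ says that $G=\frac14(\delta'u^2+\delta u^{-2})$. Therefore $u^2=2(G+\zeta)/\delta'$ and
\begin{equation}\label{eq:inose}
\zeta^2=G^2-\tfrac14\delta\delta' .
\end{equation}
This is an affine model of Inose's surface over $k$. Its coefficients are symmetric in $t$ and $t'$, which is the property that we will use. We have obtained a chain of finite field extensions
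\begin{equation}\label{eq:chain}
\CC(S\times S)\supset k(x,x',u)\supset k(\xi,\eta,u)\supset k(\xi,\eta,u^2)=k(\xi,\eta,\zeta).
\end{equation}

We carry this out for each $S_j$, and restore the index $j$. Taking fibre products over the $(t,t')$-plane, the chains \eqref{eq:chain} give generically finite maps
\[
X\times X\dashrightarrow K\dashrightarrow J\dashrightarrow I,
\]
whose composition we call $\Phi$. Thus $I$ has coordinates $t,t'$ and $\xi_j,\eta_j,\zeta_j$ for $1\leq j\leq r$, subject to the $r$ equations \eqref{eq:inose}. It has the involutions
\[
\rho_j\colon\ \zeta_j\mapsto-\zeta_j,\qquad \tau\colon\ (t,t')\mapsto(t',t),
\]
each of which fixes all the other coordinates.

\begin{proposition}\label{prop:factor}
We have $\Phi\circ\sigma=\tau\circ\rho_1\circ\cdots\circ\rho_r\circ\Phi$. Moreover, $(\rho_j)_*=-1$ on $A_0(I)$ for every $j$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:mu} (2), $\sigma$ exchanges $t$ and $t'$, fixes $\xi_j$ and $\eta_j$, and inverts $u_j$. So it changes the sign of every $\zeta_j$, which proves the first statement.

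If $r=1$, the function field of $I/\rho_1$ is $\CC(t,t',\xi_1,\eta_1)$. If $r=2$, the function field of $I/\rho_j$ is obtained by adjoining the independent variables $\xi_j,\eta_j$ to a subfield of $\CC(S_{3-j}\times S_{3-j})$, and $S_{3-j}$ is rational. In both cases $I/\rho_j$ is unirational, and Lemma \ref{lem:quot} (2) applies.
\end{proof}

\begin{proposition}\label{prop:inj}
The map $\Phi_*\colon A_0(X\times X)\to A_0(I)$ is injective on $P$.
\end{proposition}

\begin{proof}
Let $z\in P$ be nonzero. By \eqref{eq:iota}, each of the involutions $y_j\mapsto-y_j$ and $y_j'\mapsto-y_j'$ sends $z$ to $-z$. The variety $K$ is the quotient of $X\times X$ by the group generated by the involutions $(y_j,y_j')\mapsto(-y_j,-y_j')$, and these fix $z$. By Lemma \ref{lem:quot} (1), the image of $z$ in $A_0(K)$ is nonzero.

The map $K\dashrightarrow J$ is a composition of $r$ maps as in Lemma \ref{lem:bkl}, with $m=3$. Hence the image $z_J$ of $z$ in $A_0(J)$ is nonzero.

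On $J$, consider the involutions $\varepsilon_j\colon\eta_j\mapsto-\eta_j$ and $\nu_j\colon u_j\mapsto-u_j$. By Proposition \ref{prop:mu} (1), the involution $y_j\mapsto-y_j$ descends to $\varepsilon_j\nu_j$, so $(\varepsilon_j\nu_j)_*z_J=-z_J$. The quotient $J/\varepsilon_j$ is unirational by the argument of Proposition \ref{prop:factor}, with the independent variables $\xi_j,u_j$ in place of $\xi_j,\eta_j$. So $(\varepsilon_j)_*z_J=-z_J$ as well, and $z_J$ is fixed by every $\nu_j$. Since $I=J/\langle\nu_1,\dots,\nu_r\rangle$, Lemma \ref{lem:quot} (1) shows that $\Phi_*z\neq0$.
\end{proof}

\section{The quotient \texorpdfstring{$I/\tau$}{I/tau}}\label{sec:fano}

It remains to determine the action of $\tau$ on $A_0(I)$. Until Corollary \ref{cor:general} we assume that $X$ is general, in the sense of Section \ref{subsec:setup}.

Identify $\Sym^2\PP^1$ with $\PP^2$ by means of $h=(h_0:h_1:h_2)=(1:t+t':tt')$. For a binary form $g$, let $N(g)$ be the ternary form of the same degree such that
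\[
N(g)(1,t+t',tt')=g(t)g(t').
\]
Each root of $g$ gives a linear factor of $N(g)$, whose zero set consists of the divisors containing that root. No three such lines meet. Hence $\prod_jN(\delta_j)$ defines a reduced union of lines with only double points.

Give $h_0,h_1,h_2$ weight $1$, and give $\xi_j,\eta_j,\zeta_j$ weights $2d,3d,6d$. The polynomials
\[
G_j=\xi_j^3-3N(a_j)\xi_j+\tfrac{27}{2}N(b_j)-\eta_j^2,\qquad Q_j=\zeta_j^2-G_j^2+\tfrac14N(\delta_j)
\]
are homogeneous of degrees $6d$ and $12d$. Define
\[
Z_j=\{Q_j=0\}\subset\A^6,\qquad Z=\{Q_1=\dots=Q_r=0\}\subset\A^{3+3r},\qquad F=(Z\setminus\{0\})/\CC^* .
\]
The complete intersection $Z$ is flat over the space $\A^3$ with coordinates $h$. Its general fibre is a product of integral surfaces, so $Z$ is integral. By \eqref{eq:inose}, the chart $h_0=1$ of $F$ is birational to $I/\tau$.

\begin{example}
The K3 surface $y^2=x^3-3x+t^{12}$ has $\delta=27(t^{24}-4)$, so it is general. In this case $F$ is the hypersurface
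\[
\zeta^2=\Bigl(\xi^3-27h_0^8\,\xi+\tfrac{27}{2}h_2^{12}-\eta^2\Bigr)^2-\tfrac{729}{4}\prod_{c^{24}=4}(h_2-ch_1+c^2h_0)
\]
in $\PP(1,1,1,4,6,12)$. It has degree $24$, while the weights add up to $25$.
\end{example}

\begin{proposition}\label{prop:sing}
The variety $Z\setminus\{0\}$ has canonical singularities.
\end{proposition}

\begin{proof}
Since $Z$ is Gorenstein, it is enough to show that these singularities are rational. Call a point of $Z_j$ \emph{degenerate} if
\[
\zeta_j=G_j=\frac{\partial G_j}{\partial\xi_j}=\frac{\partial G_j}{\partial\eta_j}=0
\]
there. At a degenerate point we have $N(\delta_j)=0$ and $dQ_j=\frac14dN(\delta_j)$. There are finitely many degenerate points over each $h$, so they form a set of dimension at most $2$. The only one over $h=0$ is the origin.

\emph{Step 1: nondegenerate points.} Fix $h$, and expand $Q_j$ in the variables $\xi_j,\eta_j,\zeta_j$ at a nondegenerate point. Suppose that the linear term vanishes, so that $\zeta_j=0$. If $G_j$ has a value $g\neq0$ at the point, then $\partial Q_j/\partial\eta_j=4g\eta_j$ forces $\eta_j=0$. The quadratic term then restricts to $\zeta_j^2+2g\eta_j^2$ on the $(\eta_j,\zeta_j)$-plane. If $G_j$ vanishes at the point, then its linear term $\lambda$ in $\xi_j,\eta_j$ is nonzero, and the quadratic term of $Q_j$ is $\zeta_j^2-\lambda^2$. In both cases the rank is at least $2$.

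When $N(\delta_j)(h)\neq0$, the singular points of the fibre of $Z_j$ over $h$ satisfy $\zeta_j=\eta_j=\partial G_j/\partial\xi_j=0$, so there are finitely many. Lemma \ref{lem:morse} now gives the following statement. If $T$ has rational singularities and $T\to\A^3$ is dominant, then $Z_j\times_{\A^3}T$ has rational singularities above every nondegenerate point of $Z_j$.

\emph{Step 2: the hypersurface $Z_j$ has rational singularities.} Step 1 with $T=\A^3$ deals with the nondegenerate points. The degenerate points have codimension at least $3$ in $Z_j$, so $Z_j$ is normal.

Consider a degenerate point with $h\neq0$. If $h$ lies on just one of the lines $N(\delta_j)=0$, then $dQ_j\neq0$ and $Z_j$ is smooth there. Otherwise the quadratic term of $Q_j$, now in all six variables, has the form
\[
\zeta_j^2-\lambda^2+\lambda_1\lambda_2 .
\]
Here $\lambda,\lambda_1,\lambda_2$ are linear forms not involving $\zeta_j$, and $\lambda_1,\lambda_2$ are independent. Since $\lambda_1\lambda_2\neq\lambda^2$, the rank is at least $2$, and we apply Lemma \ref{lem:morse} with $T$ a point.

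Thus $Z_j\setminus\{0\}$ has rational singularities. The degree $12d$ is smaller than the sum of the weights $11d+3$, so Theorem \ref{thm:fw} deals with the origin. This finishes the case $r=1$.

\emph{Step 3: the case $r=2$.} Here $Z=Z_1\times_{\A^3}Z_2$. If a point of $Z$ has a nondegenerate image in $Z_j$, we apply Step 1 with $T=Z_{3-j}$, which is allowed by Step 2. Suppose that both images are degenerate and that the point is not the origin. Then $h\neq0$, and $h$ lies on exactly one line of $N(\delta_1)=0$ and one line of $N(\delta_2)=0$. So $dQ_1$ and $dQ_2$ are independent, and $Z$ is smooth at this point.
\end{proof}

\begin{proposition}\label{prop:rc}
The variety $F$ is rationally connected. Consequently $\tau_*=-1$ on $A_0(I)$.
\end{proposition}

\begin{proof}
The action of $\CC^*$ on $Z$ is free outside the set $\{h=0\}$, which has codimension $3$. For each coordinate $w$, the product $\CC^*\times(Z\cap\{w=1\})$ is an \'etale cover of $Z\cap\{w\neq0\}$. So the slice $Z\cap\{w=1\}$ has canonical singularities by Proposition \ref{prop:sing}. The chart $w\neq0$ of $F$ is the quotient of this slice by a cyclic group acting freely in codimension one. Hence $F$ is klt \cite[Proposition 5.20]{KM98}.

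By adjunction, the canonical sheaf of $F$ is $\OO_F(e)$ with
\[
e=12dr-(3+11dr)=dr-3=-1 .
\]
So $-K_F$ is ample, and $F$ is rationally connected by Theorem \ref{thm:zhang}. The second statement follows from Lemma \ref{lem:quot} (2).
\end{proof}

\begin{corollary}\label{cor:general}
Conjecture \ref{conj} holds for general $X$.
\end{corollary}

\begin{proof}
Let $z\in P$. By Propositions \ref{prop:factor} and \ref{prop:rc}, we have $\Phi_*\sigma_*z=(-1)^{r+1}\Phi_*z$. The cycle $\sigma_*z-(-1)^nz$ therefore lies in $P$ and in the kernel of $\Phi_*$. It vanishes by Proposition \ref{prop:inj}.
\end{proof}

We remove the generality assumption by specialization. The case $r=2$ of the next statement is Theorem \ref{thm:schoen}.

\begin{proposition}\label{prop:all}
Conjecture \ref{conj} holds for every $X$ as in Section \ref{subsec:setup}.
\end{proposition}

\begin{proof}
Let $\overline X$ be the fibre product of the Weierstrass models $\overline S_j$. Every fibre of $X\times X\to\overline X\times\overline X$ is a product of points and trees of projective lines, obtained from $\CC$ by extension of scalars. By Theorem \ref{thm:ctp}, this map induces an isomorphism on $\CH_0$.

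By \eqref{eq:iota}, the space $A_0(X)$ is spanned by the cycles $[p]-[\iota_1p]$, where $p$ is a smooth point of $\overline X$. So it suffices to prove, for any two smooth points $p$ and $p'$, that
\[
z=([p]-[\iota_1p])\times([p']-[\iota_1p'])-(-1)^n\,([p']-[\iota_1p'])\times([p]-[\iota_1p])
\]
is torsion in $\CH_0(\overline X\times\overline X)$.

Move the coefficients of the forms $a_j,b_j$ along a general line. This gives a flat projective family over a smooth pointed curve $(T,0)$, with special fibre $\overline X$ and with general fibres that are general in our sense. The involution $\iota_1$ acts on the family. After an \'etale base change, $p$ and $p'$ extend to sections, and so $z$ is the specialization of a cycle $z_T$ of the same form over $\CC(T)$.

The algebraic closure of $\CC(T)$ is isomorphic to $\CC$ as a field, so $z_T$ vanishes over it by Corollary \ref{cor:general}. Then $z_T$ vanishes over a finite extension of $\CC(T)$, and hence it is torsion over $\CC(T)$. Applying the specialization homomorphism \cite[Section 20.3]{Ful98}, we conclude that $z$ is torsion.
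\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement is birationally invariant, so we may assume that the fibration is relatively minimal. Its base is $\PP^1$ because $q(S)=0$. Let $X\to\PP^1$ be the relatively minimal Jacobian fibration. Then $\chi(\OO_X)=\chi(\OO_S)=2$, so $X$ is a surface as in Section \ref{subsec:setup}.

Choose a multisection $H$ of $S$, of degree $m$. Sending a point $p$ of a smooth fibre $C$ to the class of $mp-H|_C$ defines a map $\mu\colon S\dashrightarrow X$ as in Lemma \ref{lem:bkl}. Applying that lemma to each factor in turn, we see that $(\mu\times\mu)_*$ is injective on $A_0(S\times S)$. For $\alpha,\beta\in A_0(S)$, Proposition \ref{prop:all} gives
\[
(\mu\times\mu)_*(\alpha\times\beta-\beta\times\alpha)=\mu_*\alpha\times\mu_*\beta-\mu_*\beta\times\mu_*\alpha=0 .
\]
So $\alpha\times\beta=\beta\times\alpha$ with rational coefficients, and also with integer coefficients by Theorem \ref{thm:roitman}. This proves the first statement and (a). Part (b) follows because a projective K3 surface of Picard number at least $5$ has an elliptic fibration \cite[Chapter 11, Proposition 1.3]{Huy16}.
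\end{proof}

\begin{remark}
The passage from $S\times S$ to $I$ changes the Kodaira dimension of the relevant quotient. Let $S$ be an elliptic K3 surface with a section, let $\iota$ be the inversion on the fibres, and put $\gamma(p,p')=(p',\iota p)$. Then $\gamma_*=-\sigma_*$ on $P$, so one might try to prove that $(S\times S)/\langle\gamma\rangle$ is rationally connected. At their fixed points, however, $\gamma^{\pm1}$ has eigenvalues $1,-1,i,-i$ and $\gamma^2$ has eigenvalues $1,1,-1,-1$. By the Reid--Tai criterion the quotient has canonical singularities, so its Kodaira dimension is zero. In contrast, $\tau$ fixes the divisor $t=t'$ of $I$ pointwise.
\end{remark}

\section{Application: The generalized Hodge conjecture}\label{sec:hodge}

The generalized Hodge conjecture for a smooth projective variety $V$ states that a rational Hodge substructure of $H^*(V,\Q)$ whose types $(p,q)$ all satisfy $p,q\geq c$ is supported on a closed subset of codimension at least $c$. If $h^{n,0}(X)=1$, the substructure
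\[
{\textstyle\bigwedge^2}H^n(X,\Q)\subset H^n(X,\Q)\otimes H^n(X,\Q)\subset H^{2n}(X\times X,\Q)
\]
has no part of type $(2n,0)$, so it should be supported on a divisor. We deduce this from our results by the decomposition argument of Bloch and Srinivas.

\begin{proposition}[\cite{BS83}]\label{prop:bs}
Let $V$ be smooth and projective, and let $\Gamma\in\CH^{\dim V}(V\times V)$ act by zero on $\CH_0(V)$. Then a nonzero multiple of $\Gamma$ is supported on $D\times V$ for some divisor $D\subset V$. In particular, the image of $\Gamma^*$ in $H^*(V,\Q)$ is supported on $D$.
\end{proposition}

\begin{corollary}\label{cor:coniveau}
Let $X$ be a surface as in Theorem \ref{thm:main} or a threefold as in Theorem \ref{thm:schoen}, and let $n=\dim X$. Then $\bigwedge^2H^n(X,\Q)$ is supported on a divisor of $X\times X$.
\end{corollary}

\begin{proof}
Choose $o\in X$, and let $\pi=\Delta_X-X\times\{o\}$. Then $\pi_*[p]=[p]-[o]$, and $\pi^*$ is the identity on $H^n(X,\Q)$. Conjecture \ref{conj} for $X$ says that the correspondence
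\[
\Gamma=\bigl(\Delta_{X\times X}-(-1)^n\sigma\bigr)\circ(\pi\times\pi)
\]
acts by zero on $\CH_0(X\times X)$. For $v,w\in H^n(X,\Q)$ we have $\sigma^*(v\otimes w)=(-1)^nw\otimes v$, and so $\Gamma^*(v\otimes w)=v\otimes w-w\otimes v$. Now apply Proposition \ref{prop:bs}.
\end{proof}

\begin{corollary}
Let $S$ be an elliptic K3 surface, and let $T\subset H^2(S,\Q)$ be its transcendental part. If the only Hodge endomorphisms of $T$ are the scalars, then the generalized Hodge conjecture holds for $S\times S$. In particular, this is the case for a very general elliptic K3 surface.
\end{corollary}

\begin{proof}
In degrees other than $4$, the statement follows from the Lefschetz theorem on $(1,1)$-classes and the hard Lefschetz theorem. Write $H^2(S,\Q)=M\oplus T$, where $M$ is spanned by divisor classes. The Hodge classes of degree $4$ are spanned by $M\otimes M$, the classes of the two factors and the class of the diagonal. So they are algebraic.

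By \cite{Zar83}, the Hodge group of $T$ is $\mathrm{SO}(T)$. We have $\dim T\geq3$, since $T$ has complex multiplication when $\dim T=2$. Therefore
\[
T\otimes T=\Sym^2_0T\oplus{\textstyle\bigwedge^2}T\oplus\Q(-2),
\]
where the traceless part $\Sym^2_0T$ is irreducible and contains $H^{4,0}(S\times S)$ after complexification. A Hodge substructure of $H^4(S\times S,\Q)$ with no part of type $(4,0)$ thus projects to zero in $\Sym^2_0T$. It is then contained in the sum of $\bigwedge^2T$, $M\otimes T$, $T\otimes M$ and the algebraic classes. The first summand is supported on a divisor by Corollary \ref{cor:coniveau}, and the others are so by their definition.
\end{proof}

\begin{thebibliography}{Mum68}

\bibitem[BKL76]{BKL76}
S.~Bloch, A.~Kas and D.~Lieberman, \emph{Zero cycles on surfaces with $p_g=0$}, Compositio Math. 33 (1976).

\bibitem[BLP20]{BLP20}
G.~Bini, R.~Laterveer and G.~Pacienza, \emph{Voisin's conjecture for zero-cycles on Calabi--Yau varieties and their mirrors}, Adv. Geom. 20 (2020).

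\bibitem[BS83]{BS83}
S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[CTP16]{CTP16}
J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[Fle81]{Fle81}
H.~Flenner, \emph{Rationale quasihomogene Singularit\"aten}, Arch. Math. 36 (1981).

\bibitem[Ful98]{Ful98}
W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HM07]{HM07}
C.~Hacon and J.~McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. 138 (2007).

\bibitem[Huy16]{Huy16}
D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[Ino78]{Ino78}
H.~Inose, \emph{Defining equations of singular K3 surfaces and a notion of isogeny}, Proceedings of the International Symposium on Algebraic Geometry (Kyoto, 1977), Kinokuniya, 1978.

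\bibitem[KK17]{KK17}
A.~Kumar and M.~Kuwata, \emph{Elliptic K3 surfaces associated with the product of two elliptic curves: Mordell--Weil lattices and their fields of definition}, Nagoya Math. J. 228 (2017).

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Lat16]{Lat16}
R.~Laterveer, \emph{Some results on a conjecture of Voisin for surfaces of geometric genus one}, Boll. Unione Mat. Ital. 9 (2016).

\bibitem[LV20]{LV20}
R.~Laterveer and C.~Vial, \emph{On the Chow ring of Cynk--Hulek Calabi--Yau varieties and Schreieder varieties}, Canad. J. Math. 72 (2020).

\bibitem[Mum68]{Mum68}
D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1968).

\bibitem[Roi80]{Roi80}
A.~Roitman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. 111 (1980).

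\bibitem[Sch88]{Sch88}
C.~Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. 197 (1988).

\bibitem[Shi06]{Shi06}
T.~Shioda, \emph{Kummer sandwich theorem of certain elliptic K3 surfaces}, Proc. Japan Acad. Ser. A 82 (2006).

\bibitem[Voi96]{Voi96}
C.~Voisin, \emph{Remarks on zero-cycles of self-products of varieties}, Moduli of vector bundles, Lecture Notes in Pure and Appl. Math. 179, Dekker, 1996.

\bibitem[Voi14]{Voi14}
C.~Voisin, \emph{Chow rings, decomposition of the diagonal, and the topology of families}, Annals of Mathematics Studies 187, Princeton University Press, 2014.

\bibitem[Wat83]{Wat83}
K.-i.~Watanabe, \emph{Rational singularities with $k^*$-action}, Commutative algebra (Trento, 1981), Lecture Notes in Pure and Appl. Math. 84, Dekker, 1983.

\bibitem[Zar83]{Zar83}
Yu.~Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. 341 (1983).

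\bibitem[Zha06]{Zha06}
Q.~Zhang, \emph{Rational connectedness of log $\mathbb{Q}$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
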